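# The compressible Euler limit and the Navier–Stokes slip laws for the Boltzmann equation in general bounded domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the compressible Euler limit of the hard-sphere Boltzmann equation with specular reflection in every smooth bounded domain of $\mathbb R^3$. It holds for well-prepared data, for smooth Euler flows of any size, as long as the flow stays smooth. We also treat Maxwell's boundary condition with any accommodation coefficient in $[0,1]$, when the viscous layer is weak and the wall is at most slightly hotter than the gas. There we justify the compressible Navier–Stokes approximation with velocity slip, temperature jump and thermal creep. The error is $O(\varepsilon^{7/4})$, which is smaller than the Knudsen layer and forces the slip law. The main tool is a stability theorem for perturbations whose relative entropy is a small multiple of $\varepsilon^3$.

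## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded domain with $C^\infty$ boundary, not necessarily convex. Let $d(x)$ be the distance to $\partial\Omega$. In a thin collar $\{d\le d_0\}$, let $\bar x$ be the nearest boundary point and $n=\nabla d$ the **inward** normal. We study

$$\mathcal TF:=\partial_tF+v\cdot\nabla_xF=\frac1\varepsilon Q(F,F),\qquad Q(F,F)=\int(F'F'_*-FF_*)\,d\Sigma. \tag{1}$$

Here $d\Sigma=\frac12|v-v_*|\,d\omega\,dv_*$ and $v',v'_*=\frac12(v+v_*\pm|v-v_*|\omega)$, with $\omega\in\mathbb S^2$. For $x\in\partial\Omega$ and $v\cdot n>0$ we impose

$$F=\mathcal WF:=(1-\alpha)F\circ\mathcal R+\alpha M_w\,j[F],\qquad j[F]=\int_{v\cdot n<0}|v\cdot n|F\,dv. \tag{2}$$

In (2), $\mathcal Rv=v-2(v\cdot n)n$ and $M_w=(2\pi\theta_w^2)^{-1}e^{-|v-u_w|^2/2\theta_w}$, with $u_w\cdot n=0$. Solutions are mild solutions. For $U=(\rho,u,\theta)$ we write $M_U=\rho(2\pi\theta)^{-3/2}e^{-|v-u|^2/2\theta}$.

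### 1.1 Previous results

Without boundaries, the limit to smooth Euler flows is due to Caflisch [Ca]; see also [GJJ]. With boundaries, to my knowledge, it has been proved in two geometries.

- **The half-space.** Guo, Huang and Wang [GHW] treated $\alpha=0$. Jiang, Luo and Tang [JLT] treated $\alpha\sim\sqrt\varepsilon$ and $\alpha=1$, with wall data matched to the flow.
- **The two-dimensional disk.** Huang, Ouyang and Wang [HOW] treated $\alpha=0$, assuming $\max\theta<2\min\theta$.

These proofs use Knudsen layers of high order, which are singular at grazing velocities when the wall is curved.

Slip laws for the compressible Navier–Stokes system were derived formally by Coron [Co] and Aoki et al. [A+] for $\alpha\sim1$, and by Jiang and Wu [JW] for $\alpha=\chi\varepsilon^\beta$. The rigorous results are as follows.

- In general domains, [JW] treats $\alpha=0$ and flows of amplitude $O(\varepsilon^{3/2})$. It leaves $\alpha>0$ open.
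- Duan and Liu [DL] treat $\alpha=1$ in general domains, globally in time. They use the no-slip condition and amplitudes that vanish with $\varepsilon$.
- Duan, Liu, Yang and Zhang [DLYZ] justify the temperature jump for steady one-dimensional heat transfer.

### 1.2 Setting

Put $\delta=\sqrt\varepsilon$. All data, including $\alpha\in[0,1]$, may depend on $\varepsilon$, and "bounded" means uniformly for small $\varepsilon$. On the boundary, $f=O_\infty(h)$ means that $f/h$ is bounded in $C^\infty([0,T]\times\partial\Omega)$.

Let $p=\rho\theta$, $D_t=\partial_t+u\cdot\nabla$ and $\sigma=\nabla u+\nabla u^{T}-\frac23(\operatorname{div}u)I$. The Navier–Stokes–Fourier system is $\mathcal N(U)=0$, where

$$\mathcal N(U)=\begin{pmatrix}D_tp+\frac53p\operatorname{div}u-\frac23\varepsilon\mathfrak q\\ \rho D_tu+\nabla p-\varepsilon\operatorname{div}(\mu\sigma)\\ \frac52\rho D_t\theta-D_tp-\varepsilon\mathfrak q\end{pmatrix},\qquad \mathfrak q=\operatorname{div}(\kappa\nabla\theta)+\tfrac\mu2\,\sigma:\sigma. \tag{3}$$

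Here $\mu=\mu_0\sqrt\theta$ and $\kappa=\kappa_0\sqrt\theta$, with $\mu_0,\kappa_0>0$ defined in §2. Setting $\varepsilon=0$ gives the Euler system.

Let $U^0$ solve the Euler system on $[0,T]\times\overline\Omega$, with $u^0\cdot n=0$ on $\partial\Omega$. Assume that $U^0,u_w,\theta_w$ are bounded in $C^\infty$ and that $\rho^0,\theta^0,\theta_w\ge c>0$. Fix an upper bound $\Theta$ for $\theta^0$ and $\theta_w$. On the boundary we assume

- **(H1)** $\ \alpha\,(u^0-u_w,\ \theta^0-\theta_w)=O_\infty(\varepsilon+\alpha\sqrt\varepsilon)$;
- **(H2)** $\ 1/\theta^0-1/\theta_w\le c_0/\Theta$, where $c_0=10^{-3}$.

If $\alpha=0$, **both conditions are void**, since we may take $u_w,\theta_w$ to be the traces of $u^0,\theta^0$. If $\alpha=O(\varepsilon)$, then (H1) is void. If $\alpha/\varepsilon\to\infty$, then (H2) follows from (H1).

For $\alpha=\chi\varepsilon^\beta$, (H1) includes the regime $u-u_w,\ \theta-\theta_w=O(\varepsilon^{1-\beta})$ of [JW]. For $\alpha=1$ it includes flows of amplitude $O(\sqrt\varepsilon)$ in a vessel at rest. It also includes a gas at rest at uniform pressure whose temperature matches an arbitrary steady wall temperature.

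The slip law is $\Lambda(U)=0$ on $\partial\Omega$, where

$$\Lambda(U)=\frac\alpha\varepsilon Y_\alpha(y)-\frac1{\rho\sqrt\theta}\Big(a_1(\sigma n)_\tau+a_2\frac{\nabla_\tau\theta}{\sqrt\theta},\ \ a_3\frac{\partial_n\theta}{\sqrt\theta}+a_4\,n\cdot\sigma n\Big),\qquad y=\Big(\frac{u-u_w}{\sqrt\theta},\frac{\theta-\theta_w}{\theta}\Big). \tag{4}$$

The subscript $\tau$ denotes the tangential part. The map $Y_\alpha(y)=y+O(|y|^2)$ and the bounded coefficients $a_i(\alpha)$ are defined in §4 by the half-space problem. We prove there that, for all $\alpha\in[0,1]$,

$$a_1\ge(1-\tfrac\alpha2)\sqrt{2\pi}\,\mu_0,\qquad a_3\ge(1-\tfrac\alpha2)\sqrt{\pi/2}\,\kappa_0,\qquad a_2,a_4=O(\alpha). \tag{5}$$

For $\alpha\sim1$, (4) is the law of [A+] up to $O(\varepsilon)$. For $\alpha=0$ it is complete slip. For $\alpha=\chi\varepsilon$ it is, up to $O(\varepsilon)$, the law of [JW]:

$$\chi\rho(u-u_w)=\sqrt{2\pi}\,\mu_0(\sigma n)_\tau,\qquad \chi\rho\big(\theta-\theta_w-\tfrac14|u-u_w|^2\big)=\sqrt{\pi/2}\,\kappa_0\,\partial_n\theta .$$

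We use the following classes of $\varepsilon$-dependent functions. Let $\mathcal P$ be the space of smooth functions of $(t,\bar x,z)\in[0,T]\times\partial\Omega\times[0,\infty)$ that decay rapidly in $z$ with all derivatives.

- $\mathcal I$ consists of the functions bounded in $C^\infty([0,T]\times\overline\Omega)$.
- $\mathcal L$ consists of the functions supported in the collar that are bounded in $\mathcal P$ as functions of $(t,\bar x,d/\delta)$.
- $\mathcal U$ consists of the fields $U$ with $u\cdot n=0$ on $\partial\Omega$ and

$$(p,u,\theta)-(p^0,u^0,\theta^0)\in\delta\,(0,w,\vartheta)+\varepsilon(\mathcal I+\mathcal L)\quad\text{for some }w,\vartheta\in\mathcal L\text{ with }w\cdot n=0 .$$

Finally, put $a=1/(4\Theta)$, $\varpi=\langle v\rangle^{-4}e^{-a|v|^2}$, and

$$\|f\|^2=\iint f^2e^{a|v|^2}dv\,dx,\qquad H(F|G)=\iint\mathsf h(F|G)\,dv\,dx,\qquad \mathsf h(F|G)=F\log\frac FG-F+G .$$

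### 1.3 Results

**Theorem 1.** Assume (H1) and (H2).

**(a)** For every $N$ there is $U\in\mathcal U$ with $\mathcal N(U)\in\varepsilon^N(\mathcal I+\mathcal L)$ and $\Lambda(U)=O_\infty(\varepsilon^N)$.

**(b)** Let $U\in\mathcal U$ be any field with

$$\mathcal N(U)\in\delta^3\mathcal L+\delta^4\mathcal I,\qquad\Lambda(U)=O_\infty(\varepsilon), \tag{6}$$

and let $G>0$ be the kinetic approximation built from $U$ in §6. For every $C_0$ there are $\iota_0,\varepsilon_0,C>0$ with the following property. If $\varepsilon\le\varepsilon_0$ and

$$0\le F_0\le C_0\varpi,\qquad |F_0-M_{U(0)}|\le\iota_0,\qquad H(F_0|G(0))\le\iota_0\varepsilon^3, \tag{7}$$

then (1)–(2) has a unique solution on $[0,T]$ with $F(0)=F_0$ and $0\le F\le C\varpi$. It satisfies

$$\sup_{t\le T}H(F|G)\le C\big(H(F_0|G(0))+\varepsilon^{7/2}\big). \tag{8}$$

**(c)** Suppose also that $H(F_0|G(0))=O(\varepsilon^{7/2})$ and $\|F_0-M_{U(0)}\|_\infty\to0$; for example, $F_0=G(0)$. Then, uniformly on $[0,T]$,

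$$\|F-M_{U^0}\|\le C\varepsilon^{3/4},\qquad \sup_{x\in\Omega}\int\langle v\rangle^2|F-M_{U^0}|\,dv\to0, \tag{9}$$

$$\|F-M_U(1+\varepsilon\psi_1)\|\le C\varepsilon^{3/2},\qquad \|F-M_U(1+\varepsilon\psi_1+\varepsilon\psi_K)\|\le C\varepsilon^{7/4}. \tag{10}$$

Here $\psi_1$ is the first Chapman–Enskog corrector and $\psi_K$ is the Knudsen layer.

**(d)** The slip law is necessary. Let $F$ be as in (c). If $\tilde U\in\mathcal U$ and $\int(1,v,|v|^2)(F-M_{\tilde U})\,dv=O(\varepsilon^{3/2})$ in $L^2_{t,x}$, then $\Lambda(\tilde U)=O(\varepsilon^{1/5})$ uniformly.

**Corollary 2.** Assume (H1) and (H2). Suppose that, in a fixed neighbourhood of $\{0\}\times\partial\Omega$, $U^0$ is constant with $u^0=u_w=0$ and $\theta^0=\theta_w$. Then for small $\varepsilon$ the solution with $F_0=M_{U^0(0)}$ exists on $[0,T]$ and satisfies (9).

Under specular reflection, then, any smooth local Maxwellian that is uniform and at rest near the wall follows its Euler flow. It does so through all reflections of waves at the wall, as long as that flow stays smooth.

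**What is not proved.**

- Part (a) gives solutions of the slip problem to arbitrary order, not exact solutions. Parts (b)–(d) apply to any exact solution in $\mathcal U$.
- When (H1) fails, one expects strong, Prandtl-type layers. These are not treated.
- I believe (H2) is technical, but I have not removed it.

**Method.** We compute the entropy of $F$ relative to $G$, rather than to a Maxwellian. The resulting estimate needs a Gaussian upper bound on $F$ but no smallness. Conversely, entropy of size $\iota_0\varepsilon^3$ propagates that upper bound. This threshold is weak enough that one flat Knudsen layer suffices in any geometry.

The proof draws on several known ideas:

- the relative entropy method [Y, SR], the control of fluxes by entropy dissipation [BGL], and the Darrozès–Guiraud inequality, used for an Euler limit in [BGP];
- Guo's change of variables along characteristics [G], and its combination with small entropy in [DHWY];
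- the observation that a non-grazing particle reflects at most once on the scale $\varepsilon$ [GJZ];
- flat Knudsen layers in curved domains [OW], and viscous layer expansions [XY, IS].

## 2. The collision operator

Let $M_0=M_{(1,0,1)}$, $\mathbb E[\psi]=\int\psi M_0\,d\xi$ and $w_\gamma=e^{\gamma|\xi|^2}$. Regard $Q$ as a symmetric bilinear map and set

$$\Gamma(\varphi,\psi)=M_0^{-1}Q(M_0\varphi,M_0\psi),\qquad L\psi=-2\Gamma(1,\psi).$$

Let $P$ be the orthogonal projection of $L^2(M_0)$ onto $\ker L=\operatorname{span}(1,\xi,|\xi|^2)$. In the variable $\xi=(v-u)/\sqrt\theta$, the corresponding operators at $M_U$ are $L_U=\rho\sqrt\theta L$ and $\Gamma_U=\rho\sqrt\theta\,\Gamma$.

We use the following classical facts [CIP]. One has $L=\nu-K$, with $\nu\simeq\langle\xi\rangle$ and $\nabla\nu$ bounded, and $\mathbb E[\psi L\psi]\ge c\,\mathbb E[\nu|(I-P)\psi|^2]$. The kernel of $K$ is

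$$e^{\frac{|\xi|^2-|\xi'|^2}4}\Big[\frac{c_1}{|\xi-\xi'|}e^{-\frac{|\xi-\xi'|^2}8-\frac{(|\xi|^2-|\xi'|^2)^2}{8|\xi-\xi'|^2}}-c_2|\xi-\xi'|e^{-\frac{|\xi|^2+|\xi'|^2}4}\Big].$$

By the arithmetic–geometric mean inequality, locally uniformly in $\gamma\in(0,\frac14]$,

$$|K(\xi,\xi')|+\frac{|\xi-\xi'|}{\langle\xi\rangle}|\nabla_\xi K(\xi,\xi')|\le C\,\frac{e^{-c|\xi-\xi'|^2}}{|\xi-\xi'|}\,\frac{w_\gamma(\xi)}{w_\gamma(\xi')}. \tag{11}$$

Write $|K|$ for the operator with kernel $|K(\xi,\xi')|$. Then (11) gives

$$|K\psi|\le Cw_{1/4}\,\mathbb E[\psi^2]^{1/2},\qquad |K|\big(\langle\xi\rangle^l|\xi_3|^{-r}w_\gamma\big)\le C\langle\xi\rangle^lw_\gamma\quad(l\geq 0,\ 0\le r<1). \tag{12}$$

**Lemma 3.** Let $p\in\{2,\infty\}$, $0<\gamma<\frac14$, and let $\mathcal R$ be a reflection. Suppose that $\varphi\ge0$, $\varphi/w_{1/4}\in L^p$, and $\varphi\le C\nu^{-1}(|K|\varphi+(|K|\varphi)\circ\mathcal R)+\psi$. Then

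$$\|\varphi/w_\gamma\|_p\le C'(\|\varphi/w_{1/4}\|_p+\|\psi/w_\gamma\|_p).$$

*Proof.* Let $W=w_\gamma+\iota w_{1/4}$. By (11) and Young's inequality, $|K|$ is bounded on $WL^p$ uniformly in $\iota>0$. Splitting at $|\xi|=N$ gives

$$\|\varphi/W\|_p\le C_N\|\varphi/w_{1/4}\|_p+\tfrac CN\|\varphi/W\|_p+\|\psi/w_\gamma\|_p .$$

Take $N$ large and let $\iota\to0$. ∎

Apply this to $\varphi=L^{-1}\psi=\nu^{-1}(K\varphi+\psi)$, using coercivity and (12). We obtain

$$\|L^{-1}\psi/w_\gamma\|_p\le C\|\psi/w_\gamma\|_p\qquad(P\psi=0,\ \ p=2,\infty). \tag{13}$$

Let $\mathcal X$ be the space of smooth functions of $\xi$ all of whose derivatives are $O(w_\gamma)$ for every $\gamma>0$. If $|\varphi|,|\psi|\le w_\gamma$ with $\gamma\le\frac14$, conservation of energy gives $|\Gamma(\varphi,\psi)|\le C\langle\xi\rangle w_\gamma$.

Since $Q$ commutes with translations, it obeys Leibniz' rule. Hence $\Gamma$ preserves $\mathcal X$. So does $L^{-1}(I-P)$: take difference quotients of the equation $-2Q(M_0,M_0\varphi)=M_0\psi$ and apply (13) inductively. The components in $\ker L$ are bounded by moments of $\varphi$.

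Let $\mathsf A=\xi\otimes\xi-\frac13|\xi|^2I$ and $\mathsf B=\frac12(|\xi|^2-5)\xi$. Put $\hat{\mathsf A}=L^{-1}\mathsf A$, $\hat{\mathsf B}=L^{-1}\mathsf B$, and

$$\mu_0=\mathbb E[\mathsf A_{13}\hat{\mathsf A}_{13}],\qquad\kappa_0=\mathbb E[\mathsf B_3\hat{\mathsf B}_3],\qquad \psi_1=-\frac1{\rho\sqrt\theta}\Big(\frac12\hat{\mathsf A}:\sigma+\hat{\mathsf B}\cdot\frac{\nabla\theta}{\sqrt\theta}\Big).$$

The Chapman–Enskog computation shows that $L_U\psi_1=-(I-P)(\mathcal TM_U/M_U)$. It also shows that the five moments of $\mathcal T(M_U(1+\varepsilon\psi_1))$ are the conservative form of $\mathcal N(U)$.

Finally, write $Q(F,F)=Q^+(F,F)-\nu[F]F$. For $g=\varpi$ or $g=\langle v\rangle\varpi$,

$$Q^+(g,g)\le Cg,\qquad Q^+(\varpi,|f|)\le C\|f\|_\infty^{1/3}\|f\|_1^{2/3}. \tag{14}$$

For the first bound, $g'g'_*\le Cg\,e^{-a|v_*|^2}(\langle v'\rangle^{-3}+\langle v'_*\rangle^{-3})$ and $\int\langle v'\rangle^{-3}d\omega\le C\langle v-v_*\rangle^{-2}$. For the second, Carleman's representation gives $Q^+(\varpi,|f|)\le C\int|f(v')|\,|v-v'|^{-1}dv'$.

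## 3. A stability theorem

Let $M=M_U$ and $G=M(1+\varepsilon\Psi)$. Define the residuals

$$S=\mathcal TG-\varepsilon^{-1}Q(G,G),\qquad s=S/M,\qquad \beta=1_{v\cdot n>0}\,(\mathcal WG-G)/G,$$

and the norm $|\psi|_*^2=\int\psi^2e^{-a|v-u|^2/4}dv$. We assume the following.

- **(A1)** $U$ is bounded in $C^1_{t,x}$, with $\rho,\theta\ge c$ and $\theta\le\frac32\Theta$. On $\partial\Omega$, $u\cdot n=0$ and $\alpha(|u-u_w|+|\theta-\theta_w|)\le C\varepsilon$. Also $|\Psi|\le Ce^{a|v|^2/4}$ and $|\varepsilon\Psi|\le\frac12$.
- **(A2)** $|s|_*\le C$ and $\int_0^T\!\int_\Omega|s|_*^2\le C\varepsilon^{5/2}$.
- **(A3)** $\mathfrak m=\int(1,v,|v|^2)S\,dv$ satisfies $|\mathfrak m|\le\varepsilon^2(\Phi_0(t)+\Phi_1(d))$. Here $\Phi_0,\Phi_1\ge0$ are bounded in $L^1$, and $\Phi_1$ is supported in $[0,d_0]$.
- **(A4)** $|\beta|_*\le C\varepsilon^2$.

**Theorem 4.** Under (A1)–(A4), the conclusion of Theorem 1(b) holds. Moreover, $\sup_{t,x}\int\langle v\rangle^2|F-M|\,dv\to0$ when $\varepsilon$, $\|F_0-M(0)\|_\infty$ and $\varepsilon^{-3}H(F_0|G(0))$ tend to $0$.

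### 3.1 The entropy estimate

**Lemma 5.** If $F$ is a solution on $[0,t_1]\subset[0,T]$ with $0\le F\le C_2\varpi$, then (8) holds on $[0,t_1]$ with $C=C(C_2)$.

*Proof.* Put $H=H(F|G)$, $R=F-G$, $\phi=F/G$, $r=\phi-1$, $X=\phi\phi_*$ and $X'=\phi'\phi'_*$. Let $\Delta\psi=\psi'+\psi'_*-\psi-\psi_*$, and define the dissipation

$$D=\iiint GG_*(\sqrt{X'}-\sqrt X)^2\,d\Sigma\,dv\,dx .$$

Since $\mathsf h\ge(\sqrt F-\sqrt G)^2$ and $F+G\le C\varpi$, we have $\|R\|^2\le CH$. By (A1), $GG_*\simeq MM_*\simeq G'G'_*$, and

$$|G'G'_*-GG_*|\le C\varepsilon\,GG_*\,e^{a(|v|^2+|v_*|^2)/4}. \tag{15}$$

Along characteristics,

$$\mathcal T\mathsf h=\varepsilon^{-1}\big(Q(F,F)\log\phi-Q(G,G)\,r\big)-Sr .$$

We integrate this identity over $[0,t]\times\Omega\times\mathbb R^3$. To justify this when $F$ vanishes, replace $\phi$ by $\phi+\iota$ in $\mathsf h$ and let $\iota\downarrow0$. The gain term converges monotonically, and the other terms are dominated.

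*Collision terms.* We have $\Delta r=X'-X-(r'r'_*-rr_*)$. The usual symmetrization therefore gives

$$\int\big(Q(F,F)\log\phi-Q(G,G)r\big)dv=\frac12\iint GG_*\Big(X\log\frac{X'}X-X'+X\Big)d\Sigma\,dv+\frac12\iint(G'G'_*-GG_*)\,rr_*\,d\Sigma\,dv .$$

The bracket in the first integral is at most $-(\sqrt{X'}-\sqrt X)^2$. By (15), the second integral is at most $C\varepsilon(\int\langle v\rangle e^{a|v|^2/4}|R|\,dv)^2$. So the collision terms contribute at most $-D/(2\varepsilon)+CH$ to $dH/dt$.

*Boundary terms.* Define

$$J(t)=\sup_{0\le h\le d_0}\int_0^t\!\int_{\{d=h\}}\!\int(v\cdot n)^2R^2e^{a|v|^2/2}.$$

The function $\mathsf h$ is jointly convex and homogeneous of degree one. Hence $\mathsf h(\mathcal WF|\mathcal WG)\le\mathcal W\mathsf h(F|G)$. For $v\cdot n>0$ it follows that

$$\mathsf h(F|G)=\mathsf h(F|\mathcal WG)+F\log(1+\beta)-G\beta\le\mathcal W\mathsf h(F|G)+R\beta .$$

The operator $\mathcal W$ preserves flux. By (A4), the net entropy inflow up to time $t$ is therefore at most $C\varepsilon^2J^{1/2}$.

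*The residual.* In the collar, let $s_0$ be $(v\cdot n)^2$ times a collision invariant. Outside the collar, let it be a collision invariant. In both cases choose it so that $Ms_0$ has moments $\mathfrak m$. This is possible with coefficients $O(|\mathfrak m|)$, because the Gram matrices are uniformly positive definite.

By (13), $s=s_0+L_Us_1$ with $|s_1|_*\le C|s|_*$. By (A3),

$$\Big|\int_0^t\!\!\iint Ms_0r\Big|\le C\varepsilon^2J^{1/2}+C\varepsilon^2\int_0^t\Phi_0\sqrt H .$$

For the other part,

$$\int M(L_Us_1)\,r\,dv=\frac14\iint MM_*\,\Delta s_1\,(X'-X)\,d\Sigma\,dv+\frac12\iint MM_*\,\Delta s_1\,rr_*\,d\Sigma\,dv .$$

Factor $X'-X$ as a difference of squares, and use $MM_*(X+X')\le Ce^{-a(|v|^2+|v_*|^2)}$. After integration in $x$, Cauchy–Schwarz bounds the two terms by

$$C\sqrt D\,\Big(\int_\Omega|s|_*^2\Big)^{1/2}+C\sup_x|s|_*\,\|R\|^2 .$$

Collecting these bounds and using (A2), we get

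$$H(t)+\frac1{4\varepsilon}\int_0^tD\le H(0)+C\int_0^t(1+\Phi_0)H+C\varepsilon^{7/2}+C\varepsilon^2J(t)^{1/2}. \tag{16}$$

*The traces.* Write

$$Q(F,F)-Q(G,G)=\int\big[G'G'_*(X'-X)+(G'G'_*-GG_*)(X-1)\big]d\Sigma .$$

Use the same factorization, (15), and $GG_*|X-1|\le|R|F_*+G|R_*|$. This gives

$$\|\langle v\rangle\mathcal TR\|_{L^2_{x,v}}\le C\Big(\varepsilon^{-1}\sqrt D+\sqrt H+\Big(\int_\Omega|s|_*^2\Big)^{1/2}\Big).$$

Extend $n$ smoothly to $\Omega$. Multiply $\mathcal TR$ by $2(v\cdot n)Re^{a|v|^2/2}$ and integrate over $\{d>h\}$. Green's formula gives

$$J(t)\le C\Big(H(0)+H(t)+\int_0^t\big(H+\sqrt H\,\|\langle v\rangle\mathcal TR\|_{L^2}\big)\Big).$$

Therefore

$$\delta J(t)\le C\Big(H(0)+H(t)+\int_0^t(H+D/\varepsilon)+\varepsilon^{7/2}\Big).$$

In (16), use $\varepsilon^2J^{1/2}\le\iota\delta J+C_\iota\varepsilon^{7/2}$ with $\iota$ small, and apply Gronwall's lemma. ∎

### 3.2 Local existence

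Almost every billiard trajectory in $\Omega$ has finitely many reflections in finite time. This holds both for Lebesgue measure and for the boundary flux measure [CFS, Ch. 6]. Consider the linear problem

$$\mathcal Tf+\varsigma f=g,\qquad f=(1-\alpha)f\circ\mathcal R+\alpha h\quad\text{for }v\cdot n>0,$$

with $\varsigma\ge0$. It is solved by integration along these trajectories. The speed is constant along them, and each reflection forms a convex combination of $f$ and $h$. Hence

$$|f(0)|,\,|h|\le C\varpi\ \text{ and }\ |g|\le C\varsigma\varpi\quad\Longrightarrow\quad|f|\le C\varpi. \tag{17}$$

Now take $h=M_wj[f]$. By the interior ball condition, two reflections are at least $c|v\cdot n|/|v|^2$ apart in time. So on a short time interval the equation for $j[f]$ is a contraction in $L^\infty$. The solution preserves positivity and satisfies

$$\|f/\varpi\|_\infty\le C_w\Big(\|f(0)/\varpi\|_\infty+\int\|g/\varpi\|_\infty\,dt\Big).$$

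The same holds with the weight $\langle v\rangle\varpi$.

Suppose $0\le F_0\le C_1\varpi$, and iterate

$$\mathcal TF^{l+1}+\varepsilon^{-1}\nu[F^l]F^{l+1}=\varepsilon^{-1}Q^+(F^l,F^l)$$

with condition (2). By (14), for a time depending only on $\varepsilon$ and $C_1$, the iterates stay between $0$ and $2C_wC_1\varpi$. They contract in the norm $\|f/(\langle v\rangle\varpi)\|_\infty$. This proves local existence, and the same difference estimate proves uniqueness.

### 3.3 The upper bound

**Lemma 6.** Given $C_0$, there is $C_1\ge C_0$ such that, for every $C_2$ and $\iota>0$, the following holds when $\iota_1$ and $\varepsilon$ are small enough. Let $F$ be a solution on $[0,t_1]\subset[0,T]$ with

$$0\le F\le C_2\varpi,\qquad F_0\le C_0\varpi,\qquad|F_0-M(0)|\le\iota_1,\qquad H(F|G)\le\iota_1\varepsilon^3 .$$

Then $\varrho:=\int\langle v\rangle|F-M|\,dv\le\iota$ and $F\le C_1\varpi$.

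*Proof.* **Step 1: $\varrho$ is small.** In this step constants may depend on $C_2$. The function $f=F-M$ solves

$$\mathcal Tf+\varepsilon^{-1}\nu[M]f=\varepsilon^{-1}g-\mathcal TM,\qquad g=Q^+(F+M,f)-F\nu[f].$$

By (A1), its boundary condition is $f=\mathcal Wf+O(\varepsilon\varpi)$. By (14), $|g|\le C\min(\langle v\rangle\varpi,\varrho^{1/2})$.

Fix a large $N$ and a point $(t,x)$, and let $\mathbb B$ be the ball $B(x,N^2\varepsilon)$. Since $\|F-G\|^2\le CH$, at every time

$$\varepsilon^{-3}\int_{\mathbb B\cap\Omega}\varrho\le C_N(\sqrt{\iota_1}+\varepsilon). \tag{18}$$

Discard the velocities with $|v|>N$. If $d(x)\le N^2\varepsilon$, discard also those with $|v\cdot n(x)|<1/N$. The discarded velocities contribute at most $C/N$ to $\varrho(t,x)$.

For the other velocities, let $Z(\tau,v)$ be the backward trajectory, for $0\le\tau\le\min(t,N\varepsilon)$. It stays in $\mathbb B$. If $\mathbb B$ meets the wall, then $n$ varies by $O(N^2\varepsilon)$ on it, so $d$ is strictly monotone on each straight piece of the trajectory. Thus there is at most one reflection. There is none if $x\in\partial\Omega$ and $v\cdot n<0$.

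We claim that, for fixed $\tau$, the image of $dv$ under $Z(\tau,\cdot)$ has density at most $C\tau^{-3}$. Without reflection, $Z=x-\tau v$ and this is clear.

With a reflection at $x_b=x-\tau_bv$, the point $Z$ is the mirror image of $x-\tau v$ in the tangent plane at $x_b$. For two such velocities $v,\tilde v$,

$$x_b-\tilde x_b=(\tilde\tau_b-\tau_b)v+\tilde\tau_b(\tilde v-v),\qquad|(x_b-\tilde x_b)\cdot n(x_b)|\le C|x_b-\tilde x_b|^2 .$$

Since $|v\cdot n(x_b)|\ge1/(2N)$, it follows for small $\varepsilon$ that $|x_b-\tilde x_b|\le C_N\tau|v-\tilde v|$. On $\mathbb B$, the two mirror maps differ by at most $C_N\varepsilon|x_b-\tilde x_b|$. Hence $|Z-\tilde Z|\ge\frac\tau2|v-\tilde v|$, which proves the claim.

Apply Duhamel's formula on this time interval, multiply by $\langle v\rangle$, and integrate in $v$. The contributions are as follows.

- The starting value contributes at most $Ce^{-cN}+C_N\iota_1$.
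- The source $g$, at times $\tau\le\varepsilon/N$, contributes at most $C/N$.
- At later times, the claim, Cauchy–Schwarz and (18) bound the contribution of $g$ by $C_N(\iota_1^{1/4}+\delta)$.
- The source $\mathcal TM$ and the reflection contribute at most $C\varepsilon+C\sup j[|f|]$.

Thus

$$\varrho\le C/N+C_N(\iota_1^{1/4}+\delta)+C\sup j[|f|].$$

At a boundary point, the same argument bounds $j[|f|]$ without the last term, because there is no reflection. Choose $N$ large, and then $\iota_1$ and $\varepsilon$ small. This makes $\varrho$ and $j[|f|]$ as small as we wish.

**Step 2: the upper bound.** Now $c$ and $C$ do not depend on $C_2$. By Step 1, $\nu[F]\ge c\langle v\rangle$ and $M_wj[F]\le C\varpi$. By (14),

$$Q^+(F,F)\le\nu[M]M+C(C_2)\min(\varpi,\varrho^{1/2})\le C\langle v\rangle\varpi .$$

For the last inequality, use $\varpi$ in the minimum when $\langle v\rangle\ge C(C_2)$, and the smallness of $\varrho$ otherwise. Now (17), with $\varsigma=\nu[F]/\varepsilon$, gives $F\le C_1\varpi$ with $C_1$ independent of $C_2$. ∎

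*Proof of Theorem 4.* Take $C_2=2C_wC_1$. Suppose $F\le C_1\varpi$ up to some time. By §3.2, the solution continues for a further fixed time with $F\le C_2\varpi$. On the longer interval, Lemma 5 gives $H\le C(\iota_0+\delta)\varepsilon^3$. If $\iota_0$ and $\varepsilon$ are small, Lemma 6 restores the bound $F\le C_1\varpi$. Finitely many steps reach $T$.

The last assertion follows from the bound on $\varrho$ in Lemma 6 and from $F\le C_1\varpi$. ∎

## 4. The Knudsen layer, uniformly in α

For fixed $\alpha$, the half-space problem is studied in [BCN, CGS, GPS, JLW]. We need bounds that are uniform in $\alpha$, and one velocity derivative.

Take $n=(0,0,1)$. Let $\mathcal H=L^2(\{\xi_3>0\},\xi_3M_0\,d\xi)$, with inner product $(\cdot,\cdot)$. Define

$$\Pi\psi=\sqrt{2\pi}\,(\psi\circ\mathcal R,1),\qquad\mathcal B_\alpha\psi=\big[\psi-(1-\alpha)\psi\circ\mathcal R-\alpha\Pi\psi\big]_{\xi_3>0},\qquad\mathbf e=\big(\xi_1,\xi_2,\tfrac12|\xi|^2-2\big).$$

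The functions $1,\mathbf e_1,\mathbf e_2,\mathbf e_3$ are orthogonal in $\mathcal H$, with squared norms $(1,1,1,2)/\sqrt{2\pi}$. Call their span $\mathcal E$. Note that

$$\mathcal B_\alpha1=0,\qquad\mathcal B_\alpha\mathbf e=\alpha\mathbf e,\qquad(\mathcal B_\alpha\psi,1)=\mathbb E[\xi_3\psi].$$

**Lemma 7.** There are linear maps $b\mapsto\ell_\alpha(b)\in\mathbb R^3$ and $b\mapsto k$, defined for $b\in\mathcal H$ with $(b,1)=0$, such that

$$\xi_3\partial_\eta k+Lk=0\quad(\eta>0),\qquad\mathcal B_\alpha k(0)=b-\ell_\alpha(b)\cdot\mathbf e. \tag{19}$$

They commute with orthogonal maps of $(\xi_1,\xi_2)$. The following hold uniformly in $\alpha\in[0,1]$ and locally uniformly in $\gamma\in(0,\frac14)$.

1. $\ell_0(b)\cdot\mathbf e$ is the orthogonal projection of $b$ onto $\mathcal E$. Also $\ell_\alpha=\ell_0+O(\alpha)$ and $\ell_\alpha(c\cdot\mathbf e)=c$.
2. If $|b|\le w_\gamma$, then $|k|\le Cw_\gamma e^{-c\eta}$ and $|k(\eta)-k(0)|\le Cw_{2\gamma}\min(1,\eta/|\xi_3|)$.
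3. If also $|\nabla b|\le w_\gamma$, then $k\in W^{1,1}_{\rm loc}(\{\eta>0\})$, and

$$|\partial_\eta k|+|\nabla_\xi k|\le Cw_{2\gamma}\,\mathbf w,\qquad\mathbf w=e^{-c\eta}\big(1+|\xi_3|^{-1/4}+|\xi_3|^{-1}e^{-c\eta/|\xi_3|}\big).$$

*Proof.* We use the solution of the Milne problem with zero mass flux [BCN]. For every bounded, compactly supported $g$, the equation in (19) has a solution $\psi=\psi_\infty+k$ with

$$\psi(0)|_{\xi_3>0}=g,\qquad\psi_\infty\in\mathcal E,\qquad\int_0^\infty\mathbb E[\nu k^2]\,d\eta<\infty .$$

Let $\mathcal Ag=\psi(0)\circ\mathcal R\in\mathcal H$ be its outgoing trace.

*A strict contraction.* For $\varphi\in\ker L$, the flux $\mathbb E[\xi_3\varphi k]$ is constant in $\eta$ and square integrable, so it vanishes. Then $\mathbb E[kL\varphi]=0$ for $\varphi=\hat{\mathsf A}_{13},\hat{\mathsf A}_{23},\hat{\mathsf B}_3$, so the fluxes of these three functions vanish too.

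No nonzero element of $\ker L$ has all these fluxes equal to zero. Indeed, for $c_*+c\cdot\xi+\frac{c_4}2(|\xi|^2-5)$, the choices $\varphi=1,\ \xi_3,\ \hat{\mathsf A}_{i3},\ \hat{\mathsf B}_3$ give $c_3,\ c_*,\ \mu_0c_i,\ \kappa_0c_4$. Thus $Pk$ is controlled by $(I-P)k$, and

$$\mathbb E[\nu k^2]\le C\,\mathbb E[kLk].$$

The function $E(\eta)=\mathbb E[\xi_3k^2]=2\int_\eta^\infty\mathbb E[kLk]$ therefore satisfies $-E'\ge cE$. Also $\mathbb E[|\xi_3|k(0)^2]=2\int_0^\infty\mathbb E[\operatorname{sgn}(\xi_3)\,kLk]$. Hence

$$\|g-\psi_\infty\|_{\mathcal H}^2+\int_0^\infty e^{2c\eta}\,\mathbb E[\nu k^2]\,d\eta\le CE(0)=C\big(\|g\|_{\mathcal H}^2-\|\mathcal Ag\|_{\mathcal H}^2\big). \tag{20}$$

This gives uniqueness, and extends the solution operator to all of $\mathcal H$.

The vanishing fluxes show that $g-\mathcal Ag\perp\mathcal E$, so $\mathcal A$ preserves $\mathcal E^\perp$. On that space $\|g\|_{\mathcal H}\le\|g-\psi_\infty\|_{\mathcal H}$. By (20), $\mathcal A$ has norm strictly less than $1$ there.

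*Solving (19).* Write $b=\ell_0(b)\cdot\mathbf e+b^\perp$ with $b^\perp\in\mathcal E^\perp$, and take

$$g=(I-(1-\alpha)\mathcal A)^{-1}b^\perp .$$

This inverse is bounded on $\mathcal E^\perp$ uniformly in $\alpha$. Then $\Pi\psi(0)=0$ and $\mathcal B_\alpha\psi(0)=b^\perp$. Write $\psi_\infty=c_*+c_\infty\cdot\mathbf e$. Then $k=\psi-\psi_\infty$ solves (19) with $\ell_\alpha(b)=\ell_0(b)+\alpha c_\infty$. This proves 1.

*Pointwise bounds.* Put $q=Kk$ and $\varkappa=\nu/|\xi_3|$. Decrease $c$ so that $4c\le\varkappa$. Let $I=(0,\eta)$ if $\xi_3>0$, and $I=(\eta,\infty)$ if $\xi_3<0$. Then

$$k(\eta)=1_{\xi_3>0}\,e^{-\varkappa\eta}k(0)+\nu^{-1}\int_I\varkappa e^{-\varkappa|\eta'-\eta|}q(\eta')\,d\eta'. \tag{21}$$

The boundary condition gives $k(0)=(1-\alpha)k(0)\circ\mathcal R+O(w_\gamma)$ for $\xi_3>0$. So $k^\sharp=\sup_\eta e^{c\eta}|k|$ satisfies

$$k^\sharp\le C\nu^{-1}\big(|K|k^\sharp+(|K|k^\sharp)\circ\mathcal R\big)+Cw_\gamma .$$

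By (12) and (20), $\|e^{c\eta}q\|_{L^2_\eta}\le Cw_{1/4}$. Cauchy–Schwarz in (21) then gives $k^\sharp\le C(1+|\xi_3|^{-1/2})w_{1/4}$. The last display and (12) improve this to $k^\sharp\le Cw_{1/4}$. Lemma 3 gives $k^\sharp\le Cw_\gamma$.

The equation now gives $|\partial_\eta k|\le C\langle\xi\rangle w_\gamma e^{-c\eta}/|\xi_3|$. This proves 2.

*Derivatives.* Interpolate the bounds on $k$ and $\partial_\eta k$, and use (11) and (12). This yields

$$|q(\eta')-q(\eta)|\le C\langle\xi\rangle w_\gamma|\eta'-\eta|^{3/4}e^{-c\min(\eta,\eta')},\qquad|\nabla_\xi q|\le C\langle\xi\rangle w_\gamma e^{-c\eta}.$$

Rewrite (21) as

$$k-\frac q\nu=1_{\xi_3>0}\,e^{-\varkappa\eta}\Big(k(0)-\frac{q(\eta)}\nu\Big)+\frac1\nu\int_I\varkappa e^{-\varkappa|\eta'-\eta|}\big(q(\eta')-q(\eta)\big)d\eta'.$$

In the rest of the proof we omit factors $\langle\xi\rangle^lw_\gamma$. The last integral is $O(|\xi_3|^{3/4}e^{-c\eta})$. This bounds $|\partial_\eta k|=\varkappa|k-q/\nu|$ as claimed. It also shows that $k$ is continuous across $\xi_3=0$ when $\eta>0$.

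Since $|\nabla\varkappa|\le C\varkappa(1+|\xi_3|^{-1})$, the gradient of the integral is $O((1+|\xi_3|^{-1/4})e^{-c\eta})$. This proves 3 for $\xi_3<0$, including the bound $|\nabla k(0)|\le C(1+|\xi_3|^{-1/4})$. The boundary condition transfers this last bound to $\xi_3>0$. Differentiating the first term then completes the proof. ∎

### The slip law

Fix a boundary point and use an orthonormal frame whose third vector is $n$. Put

$$m=\frac{M_w\,j[M]}M=(1-y_3)^{-2}\exp\Big(\frac{|\xi|^2}2-\frac{|\xi+(y_1,y_2,0)|^2}{2(1-y_3)}\Big).$$

Then $(1-m,1)=0$ and $1-m=y\cdot\mathbf e+O(|y|^2)$. For $G=M(1+\varepsilon\Psi)$, direct substitution gives

$$(G-\mathcal WG)/M=\alpha(1-m)(1+\varepsilon\Pi\Psi)+\varepsilon\mathcal B_\alpha\Psi. \tag{22}$$

Let $U\in\mathcal U$ and let $\varepsilon$ be small. By (H2), $m$ and all its derivatives in $(y,\xi)$ are $O(w_\gamma)$, where $\gamma=c_0\theta/\Theta$. The same holds along the segment from $0$ to $y$. We define

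$$Y_\alpha(y)=\ell_\alpha(1-m),\qquad\Lambda(U)=\ell_\alpha\Big(\frac\alpha\varepsilon(1-m)+\mathcal B_\alpha\psi_1\Big).$$

By the symmetry in Lemma 7, $\Lambda$ has the form (4), with

$$a_1=\ell_\alpha(\mathcal B_\alpha\hat{\mathsf A}_{13})_1,\quad a_2=\ell_\alpha(\mathcal B_\alpha\hat{\mathsf B}_1)_1,\quad a_3=\ell_\alpha(\mathcal B_\alpha\hat{\mathsf B}_3)_3,\quad a_4=\tfrac34\ell_\alpha(\mathcal B_\alpha\hat{\mathsf A}_{33})_3 .$$

On functions even in $\xi_3$ we have $\mathcal B_\alpha=\alpha(I-\Pi)$. Hence $a_2,a_4=O(\alpha)$.

At $\alpha=0$, Gaussian integration gives

$$a_1=\sqrt{2\pi}\,\mu_0,\qquad a_3=\sqrt{\pi/2}\,\kappa_0,\qquad Y_0=\big(y_1,\ y_2,\ y_3-\tfrac14(y_1^2+y_2^2)\big).$$

Together with $\ell_\alpha=\ell_0+O(\alpha)$, this gives the law for $\alpha=\chi\varepsilon$ stated in §1.2.

To finish the proof of (5), let $\alpha>0$. Let $k$ correspond to $b=\mathcal B_\alpha\hat{\mathsf A}_{13}$, and put

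$$\Phi=k(0)-\hat{\mathsf A}_{13}+\frac{a_1}\alpha\mathbf e_1,\qquad\Phi_-=\Phi\circ\mathcal R-\Pi\Phi .$$

Then $\mathcal B_\alpha\Phi=0$. Compute $\mathbb E[\xi_3\Phi^2]$ and $\mathbb E[\xi_3\mathbf e_1\Phi]$ in two ways: from the vanishing fluxes of $k$, and from this boundary condition. The result is

$$E(0)-\frac{2a_1\mu_0}\alpha=-\alpha(2-\alpha)\|\Phi_-\|_{\mathcal H}^2,\qquad\mu_0=\alpha(\Phi_-,\mathbf e_1).$$

Since $E(0)\ge0$, Cauchy–Schwarz gives $a_1\ge(1-\frac\alpha2)\mu_0/\|\mathbf e_1\|_{\mathcal H}^2$. The same argument with $\hat{\mathsf B}_3,\mathbf e_3,\kappa_0$ gives the bound on $a_3$.

## 5. The fluid fields: proof of Theorem 1(a)

The class $\mathcal L$ is an ideal in the algebra $\mathcal I+\mathcal L$. It is stable under time and tangential derivatives, and

$$d\cdot\mathcal L\subset\delta\mathcal L,\qquad\partial_n\mathcal L\subset\delta^{-1}\mathcal L .$$

Let $U\in\mathcal U$. Then smooth functions of $U$ lie in $\mathcal I+\delta\mathcal L$, and $\nabla U\in\mathcal I+\mathcal L$. Also $(u\cdot n)\mathcal L\subset\delta\mathcal L$, so $D_t$ preserves $\mathcal L$.

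Fix a cutoff $\zeta(d)$, supported in the collar and equal to $1$ near $d=0$. We regard a profile in $\mathcal P$ as an element of $\mathcal L$ by multiplying it by $\zeta$. The errors this causes lie in $\delta^N\mathcal L$ for every $N$.

### Two linear problems

We need solutions of two linear problems, with no initial data prescribed. In both cases we extend $U^0$, the coefficients and the data to slightly negative times by a linear extension operator in $t$. This keeps $u^0\cdot n=0$ on the boundary. We then cut off the data near the new initial time, and solve with zero initial values.

**The interior problem.** This is the Euler system linearized at $U^0$, with prescribed source and prescribed normal velocity on $\partial\Omega$. It is symmetrizable hyperbolic. The boundary is characteristic of constant multiplicity, and the boundary condition is maximal dissipative. By [Gu, Se], smooth compatible data give a unique smooth solution. Its $C^\infty$ bounds depend only on those of the coefficients and data.

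**The layer problem.** The unknown is $W=(w,\vartheta)$, with $w$ tangent to $\partial\Omega$:

$$(\partial_t+\nabla_{u^0}+\mathsf bz\partial_z+\mathsf C-\mathsf D\partial_z^2)W=f,\qquad(\lambda W-\mathsf E\partial_zW)|_{z=0}=(1+\lambda)g. \tag{23}$$

The coefficients depend only on $(t,\bar x)$ and are $O_\infty(1)$. The matrices $\mathsf D$ and $\mathsf E$ act on $w$ and on $\vartheta$ as uniformly positive scalars. We claim that if $f$ is bounded in $\mathcal P$ and $g=O_\infty(1)$, there is a solution bounded in $\mathcal P$, uniformly in $\lambda\ge0$.

Subtracting $(1+\lambda)(\lambda+\mathsf E)^{-1}ge^{-z}$ reduces the problem to $g=0$. Multiplication by $\langle z\rangle^{2N}W$ then gives

$$\frac d{dt}\|\langle z\rangle^NW\|_{L^2}^2+c\|\langle z\rangle^N\partial_zW\|_{L^2}^2+c\lambda\|W|_{z=0}\|_{L^2}^2\le C\|\langle z\rangle^N(W,f)\|_{L^2}^2 .$$

Now apply $l$ time or tangential derivatives to the weak formulation. The commutators with $\nabla_{u^0}$ and $\mathsf C$ have order at most $l$.

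The commutators with $\mathsf bz\partial_z$, with $\mathsf D$, and with the boundary form $\lambda\mathsf D\mathsf E^{-1}$ involve derivatives of order less than $l$ of $\partial_zW$ or of $\sqrt\lambda\,W|_{z=0}$. They carry at most one more power of $z$. After Young's inequality, they are bounded by a small multiple of the dissipation of order $l$, the energy, and dissipations of lower order.

Induction on $l$, for all $N$ at once, bounds all these derivatives. The equation then bounds the $z$-derivatives. For existence, add a small tangential Laplacian and pass to the limit using these estimates.

### The iteration

Put $\lambda=\alpha/\delta$. Say that $U\in\mathcal U$ has *order* $j$ if

$$\mathcal N(U)\in\delta^j\mathcal L+\delta^{j+1}\mathcal I,\qquad\Lambda(U)=O_\infty\big((1+\lambda)\delta^{j-1}\big).$$

By (H1), $\frac\alpha\varepsilon y=O_\infty(1+\lambda)$ for every $U\in\mathcal U$. In particular, $U^0$ has order $1$.

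Let $U$ have order $j\ge1$. In the variables $(p,u,\theta)$, add

$$V=\delta^j(0,w,\vartheta)+\delta^{j+1}(w_p,w_nn,0)+\delta^{j+1}V^I,$$

where $w,\vartheta,w_p,w_n\in\mathcal L$, $w\cdot n=0$ and $V^I\in\mathcal I$.

We compute $\mathcal N(U+V)-\mathcal N(U)$ modulo $\delta^{j+1}\mathcal L+\delta^{j+2}\mathcal I$. Because $w$ is tangential, the terms quadratic in $V$ lie in this space. So do the products of $V$ with $U-U^0$, and the errors from freezing coefficients at $d=0$ in the layer terms.

What remains is $\delta^{j+1}$ times the linearized Euler operator applied to $V^I$, plus $\delta^j$ times the following expressions:

$$\begin{array}{ll}\text{tangential momentum:}&\rho^0(\partial_t+\nabla_{u^0}+\mathsf bz\partial_z)w-\mu\,\partial_z^2w+\cdots\\ \text{temperature:}&\frac52\rho^0(\partial_t+\nabla_{u^0}+\mathsf bz\partial_z)\vartheta-\kappa\,\partial_z^2\vartheta+\cdots\\ \text{pressure:}&\frac53p^0(\partial_zw_n+\operatorname{div}_\tau w)-\frac23\kappa\,\partial_z^2\vartheta+\cdots\\ \text{normal momentum:}&\partial_zw_p+\cdots\end{array}$$

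Here $\mathsf b=\partial_n(u^0\cdot n)$, and all coefficients are evaluated at $U^0$ on the wall. The dots are linear terms of order zero in $W=(w,\vartheta)$.

On the boundary, with $\mathsf E=\operatorname{diag}(a_1,a_3)/\rho^0$,

$$\Lambda(U+V)-\Lambda(U)=\delta^{j-1}\operatorname{diag}\big((\theta^0)^{-1/2},(\theta^0)^{-1}\big)(\lambda W-\mathsf E\partial_zW)+O_\infty\big((1+\lambda)\delta^j\big).$$

By (5), $\mathsf E$ is uniformly positive. We choose $V$ in three steps.

1. Solve (23) for $W$, to cancel $\Lambda(U)$ and the first two layer residuals.
2. Integrate from $z=\infty$ to find $w_n$ and $w_p$, cancelling the other two layer residuals.
3. Solve the interior problem for $V^I$, with normal velocity $-w_n|_{z=0}$, to cancel the interior residual.

Then $U+V\in\mathcal U$ has order $j+1$. Since $\lambda\le1/\delta$, induction proves (a). ∎

## 6. The kinetic approximation

Let $U\in\mathcal U$ satisfy (6), and put $M=M_U$. We first note that

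$$\tfrac\alpha\varepsilon\,y=O_\infty(1). \tag{24}$$

This is clear where $\alpha/\varepsilon$ is bounded. Where $\alpha/\varepsilon$ is large, $y$ is small by (H1). Then (24) follows from $Y_\alpha(y)=(I+O(y))y$ and $\frac\alpha\varepsilon Y_\alpha(y)=O_\infty(1)$.

Write $\mathcal T_M\psi=M^{-1}\mathcal T(M\psi)$. The residual of $M(1+\varepsilon\Psi)$ is

$$s[\Psi]=\mathcal T_M(1+\varepsilon\Psi)+L_U\Psi-\varepsilon\Gamma_U(\Psi,\Psi).$$

Let $\mathcal L\otimes\mathcal X$ denote finite sums $\sum c_i(t,x)\varphi_i(\xi)$ with $c_i\in\mathcal L$ and fixed $\varphi_i\in\mathcal X$. We use the same notation for other classes of coefficients.

### Step 1: the second Chapman–Enskog corrector

Let $\psi_2$ solve

$$L_U\psi_2=\Gamma_U(\psi_1,\psi_1)-(I-P)\mathcal T_M\psi_1. \tag{25}$$

We have $\mathcal T=D_t+\sqrt\theta\,\xi\cdot\nabla$. So the only terms of $\mathcal T_M\psi_1$ outside $(\mathcal I+\mathcal L)\otimes\mathcal X$ come from two normal derivatives of the leading layer $\delta(w,\vartheta)$. They are multiples of

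$$\xi_n\,\hat{\mathsf A}:(n\otimes\partial_n^2w)\qquad\text{and}\qquad\xi_n\,(\hat{\mathsf B}\cdot n)\,\partial_n^2\vartheta,\qquad\text{where }\xi_n=\xi\cdot n.$$

Both are even in $\xi_n$, and $L$ commutes with reflections. We may therefore take

$$\psi_2=\delta^{-1}\psi^e+\psi^r,\qquad\psi^e\in\mathcal L\otimes\mathcal X\ \text{ even in }\xi_n,\qquad\psi^r\in(\mathcal I+\mathcal L)\otimes\mathcal X .$$

We now modify $\psi^e$ by even elements of $\ker L$, which does not affect (25). First add $\zeta e^{-d/\delta}\,c\cdot\mathbf e$, where $c=-\ell_\alpha(\psi^e-\Pi\psi^e)|_{d=0}$. Then subtract $\mathbb E[\xi_n^2\psi^e]$. After these changes,

$$\ell_\alpha(\mathcal B_\alpha\psi^e)=0\ \text{ on }\partial\Omega,\qquad\mathbb E[\xi_n\varphi\,\psi^e]=0\ \text{ for all }\varphi\in\ker L. \tag{26}$$

The second identity holds by parity for even $\varphi$, and by construction for $\varphi=\xi_n$.

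Let $s_F=s[\psi_1+\varepsilon\psi_2]$. By (25),

$$(I-P)s_F=\varepsilon^2\big[(I-P)\mathcal T_M\psi_2-\Gamma_U(\psi_2,2\psi_1+\varepsilon\psi_2)\big]\in(\varepsilon^2\mathcal I+\varepsilon\mathcal L)\otimes\mathcal X .$$

For $\varphi=1,v,|v|^2$, the moments of $Ms_F$ are the conservative form of $\mathcal N(U)$, plus

$$\varepsilon^2\Big(\partial_t\int\varphi M\psi_2\,dv+\operatorname{div}\int v\,\varphi M\psi_2\,dv\Big).$$

Every term lies in $\delta^3\mathcal L+\delta^4\mathcal I$, except possibly $\delta^3\partial_n\int(v\cdot n)\varphi M\psi^e\,dv$. This term lies there too, by (26) and $(u\cdot n)\mathcal L\subset\delta\mathcal L$.

Thus $|s_F|_*\le C\varepsilon^2+C\varepsilon\langle d/\delta\rangle^{-2}$, and $s_F$ satisfies (A2). It satisfies (A3) with $\Phi_0=C$ and $\Phi_1=C\delta^{-1}\langle d/\delta\rangle^{-2}$.

### Step 2: the Knudsen layer

At each $(t,\bar x)$, let $k$ be given by Lemma 7 with

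$$b=-\frac\alpha\varepsilon(1-m)-\mathcal B_\alpha(\psi_1+\delta\psi^e).$$

Then $(b,1)=0$, and $\ell_\alpha(b)=-\Lambda(U)$ by (26). By symmetry, $k$ does not depend on the choice of tangent frame.

By (24), in a smooth local frame, $b$ and its derivatives in $(t,\bar x,\xi)$ are $O(w_\gamma)$, with $\gamma=c_0\theta(t,\bar x)/\Theta$. By linearity, Lemma 7 also bounds the derivatives of $k$ in $(t,\bar x)$. Define

$$\psi_K=\zeta(d)\,k(t,\bar x,\eta+\varepsilon^2,\xi),\qquad\eta=\rho\,d/\varepsilon,\qquad\Psi^0=\psi_1+\varepsilon\psi_2+\psi_K .$$

Here $\rho$ and $\xi$ are evaluated at $(t,x)$. The shift by $\varepsilon^2$ regularizes the grazing singularity.

Let $\mathsf g=e^{c_0|v|^2/\Theta}$. We take the collar so thin that $\theta(t,\bar x)\le\frac32\theta(t,x)$ in it. Then $|\Psi^0|\le C\mathsf g^2$, and $\langle v\rangle^lw_{2\gamma}\le C_l\,\mathsf g^4$ for every $l$. Our value of $c_0$ ensures that $\mathsf g^{24}e^{-a|v-u|^2/4}$ still has Gaussian decay.

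Since $|u\cdot n|\le Cd$,

$$\varepsilon\mathcal T\eta=\rho\sqrt\theta\,\xi_n+O(\varepsilon\eta\langle v\rangle).$$

So, by (19), the leading terms of $\varepsilon\mathcal T_M\psi_K+L_U\psi_K$ cancel. Applying $\mathcal T$ to $\xi$, $\bar x$, $\zeta$, $\log M$ or the frame gives $O(\langle v\rangle^3)$. Lemma 7 therefore shows that $s_K=s[\Psi^0]-s_F$ satisfies

$$|s_K|\le C\varepsilon\,\mathsf g^4\langle\eta\rangle\,\mathbf w(\eta+\varepsilon^2,\xi_n).$$

Now $\int_{\mathbb R}\xi_3^{-2}e^{-2c\eta/|\xi_3|}d\xi_3=1/(c\eta)$. Hence

$$|\mathsf g^8s_K|_*\le C\varepsilon\,e^{-c\eta}(\eta+\varepsilon^2)^{-1/2}. \tag{27}$$

The right side is bounded, and the integral of its square over $\Omega$ is $O(\varepsilon^3|\log\varepsilon|)$. So $s_K$ satisfies (A2). It satisfies (A3) with $\Phi_1=C\varepsilon^{-1}e^{-cd/\varepsilon}(d/\varepsilon)^{-1/2}$.

On the boundary, (19) shows that the right side of (22), for $\Psi=\Psi^0$, equals

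$$\varepsilon\Lambda(U)\cdot\mathbf e+\varepsilon^2\mathcal B_\alpha\psi^r+\varepsilon\mathcal B_\alpha\big(k(\varepsilon^2)-k(0)\big)+\varepsilon\alpha(1-m)\Pi\Psi^0 .$$

Each term is $O(\varepsilon^2)$ in the norm $|\cdot|_*$. For the first, use (6). For the third, use Lemma 7 and $\int\min(1,\varepsilon^2/|\xi_3|)^2d\xi_3=4\varepsilon^2$. For the fourth, use (24).

### Step 3: positivity

Let $\chi(v)$ be the indicator of $\{\varepsilon\mathsf g^4\le1\}$, and define

$$G=M(1+\varepsilon\chi\Psi^0).$$

Then $|\varepsilon\chi\Psi^0|\le C\delta$. Together with (24), this gives (A1).

The cutoff $\chi$ commutes with $\mathcal T$, and $1-\chi\le\varepsilon^2\mathsf g^8$. It changes the residual by

$$-\varepsilon(1-\chi)\mathcal T_M\Psi^0-L_U\big((1-\chi)\Psi^0\big)+\varepsilon\Gamma_U\big((1-\chi)\Psi^0,(1+\chi)\Psi^0\big).$$

This is at most $C\varepsilon^2(\mathsf g^{12}+\mathsf g^8|s_K|)$ in absolute value. By (27), it is $O(\varepsilon^2)$ in the norm $|\cdot|_*$. The change in (22) is $O(\varepsilon^3)$ in the same norm.

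Therefore $G$ satisfies (A1)–(A4).

## 7. End of the proofs

**Theorem 1(b).** Apply Theorem 4 to $G$.

**Theorem 1(c).** By (8), $\|F-G\|\le C\varepsilon^{7/4}$. The construction gives

$$\|\varepsilon^2M\psi_2\|\le C\varepsilon^{7/4},\qquad\|\varepsilon M\psi_K\|\le C\varepsilon^{3/2},\qquad\|\varepsilon M\psi_1\|\le C\varepsilon,\qquad\|M-M_{U^0}\|\le C\varepsilon^{3/4}.$$

The cutoff $\chi$ costs $O(\varepsilon^3)$. These bounds prove (10) and the first part of (9). The second part follows from Theorem 4 and $|U-U^0|\le C\delta$.

**Theorem 1(d).** The five moments of $M\psi_1$ vanish. So (10) and the hypothesis give $\|\tilde U-U\|_{L^2_{t,x}}=O(\varepsilon^{3/2})$.

Pass to the variables $(t,\bar x,z)$ with $0\le z\le1$. There $\tilde U-U$ is $O(\varepsilon^{5/4})$ in $L^2$ and is bounded in $C^\infty$. By interpolation, it is $O(\varepsilon^{6/5})$ in $C^1$. Hence $|\Lambda(\tilde U)-\Lambda(U)|\le C\varepsilon^{-1}\varepsilon^{6/5}$, and (6) concludes the proof. ∎

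**Corollary 2.** In §5, solve all the linear problems with zero data at $t=0$. This is possible because, at each stage, the following two properties hold:

- the interior residual vanishes near $\{0\}\times\partial\Omega$;
- the layer and boundary residuals vanish for small $t$.

They hold for $U^0$. They make the data compatible, and they persist by finite speed of propagation. We obtain $U$ satisfying (6), with $U(0)=U^0(0)$. It is constant near $\{0\}\times\partial\Omega$ and has no layer for small $t$. In particular $\psi^e=\psi_K=0$ at $t=0$.

Write $\psi_1(0)=\sum c_i(x)\varphi_i(\xi)$, where $\varphi_i\in\mathcal X$, $P\varphi_i=0$, and the $c_i$ vanish near $\partial\Omega$. Add to $\Psi^0$ the initial layer

$$\psi_I=-\sum c_i(x)\,(e^{-\tau L}\varphi_i)(\xi),\qquad\tau=\rho\sqrt\theta\,t/\varepsilon .$$

By the spectral gap, (12) and Duhamel's formula for $L=\nu-K$, we have $|e^{-\tau L}\varphi_i|\le Ce^{-c\tau}w_{1/4}$. Lemma 3 improves $w_{1/4}$ to $w_\gamma$ for every $\gamma>0$. Differentiating Duhamel's formula and using (11) gives the same bound for first derivatives.

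Since $\varepsilon\mathcal T\tau=\rho\sqrt\theta+O(\varepsilon\tau\langle v\rangle)$, the initial layer changes $s$ by $O(\varepsilon e^{-ct/\varepsilon})$ in the norm $|\cdot|_*$. It does not change $\beta$. So (A1)–(A4) still hold, with $\Phi_0=C+C\varepsilon^{-1}e^{-ct/\varepsilon}$.

Now $G(0)=M_{U^0(0)}(1+\varepsilon^2\chi\psi^r)$, so $H(M_{U^0(0)}|G(0))=O(\varepsilon^4)$. Theorem 4 applies, and (9) follows as above. ∎
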